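# A central limit theorem for eigenvalue counts in the Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of eigenvalues of the Anderson model below a given energy is asymptotically normal, and that the density of states is continuous. Both results hold in every dimension, at every energy and at every strength of the disorder, for a class of single-site laws containing the uniform and the Gaussian ones. No localization is assumed.

## Introduction

The existence of the integrated density of states of a random Schrödinger operator is a law of large numbers for its eigenvalues (cf. [AW]). In dimension one the corresponding central limit theorem goes back to Reznikova [R], see also Kirsch and Pastur [KP]. In higher dimensions it was proved for polynomial test functions by Grinshpon and White [GW], and for $C^1$ test functions by Dolai [D]. Germinet and Klopp [GK] counted eigenvalues in shrinking intervals inside the region of localization. To our knowledge, the central limit theorem for the counting function at an arbitrary energy has remained open for $d\ge2$.

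A related problem concerns the mean. Wegner [W] showed in 1981 that a bounded single-site density gives a bounded density of states. More regularity is known in dimension one [ST], for the Cauchy law [L], at large disorder [CFS], [BCKP], and in the region of localization [DKM]. For weak uniform or Gaussian disorder and $d\geq 2$, we know of no earlier proof even of continuity.

Let $V_x$, $x\in\mathbb Z^d$, be iid random variables with law $\mu$ and density $\varphi$. The coupling constant is included in $\mu$. For a box $\Lambda=\prod_{i=1}^d\{1,\dots,n_i\}$ with $n_i\ge2$ we put
$$H_\Lambda=\Delta_\Lambda+V,$$
where $\Delta_\Lambda$ is the adjacency matrix of $\Lambda$ and $V$ is the diagonal matrix of the $V_x$. By $\Lambda\to\infty$ we mean $\min_i n_i\to\infty$. We write $N(H,E)$ for the number of eigenvalues of $H$ in $(-\infty,E]$. The *integrated density of states* is the limit of $\mathbb E N(H_\Lambda,E)/|\Lambda|$, and its derivative is the *density of states*.

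The last step of our proof of asymptotic normality follows the argument by which Volný [V] proved the central limit theorem for fields of martingale differences. Of the hypotheses of McLeish's theorem [Mc], only the convergence of the sum of squares is difficult. He obtains it from asymptotic independence at a fixed block size, and passes to large boxes by tiling and the triangle inequality in $L^1$. No rate of mixing is needed, which suits a model where no decay of the Green function is available.

In [V] the asymptotic independence comes from ergodicity of one transformation. Here it needs a new argument. Cutting the box into blocks changes $N(H_\Lambda,E)$ by at most a multiple of the size of the cut, but this bound alone is too weak.

**Example.** Let $V_x$ be uniform on $[-1/2,1/2]$ and let $Z_\Lambda=\min\{|\sum_{x\in\Lambda}V_x|,\,|\partial\Lambda|\}$. Like the counting function, $Z_\Lambda$ changes by at most 1 when one $V_x$ is changed, and it is additive up to boundary terms. For cubes in dimension $d\ge3$, however, $Z_\Lambda/\sqrt{|\Lambda|}$ converges to the absolute value of a normal variable.

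For $d=2$ the boundary terms and the fluctuations have the same order, and a boundary comparison method was recently developed by Su [S] for planar optimization problems. For $d\ge3$ the boundary bound exceeds the fluctuations. Our purpose is to show that for eigenvalues the cuts are nevertheless negligible in every dimension.

## Main results

We make the following assumption.

**(H)** The density $\varphi$ is bounded, vanishes outside an open set $J$, and is bounded away from zero on every compact subset of $J$.

**Theorem 1.** *Let $d\geq1$, let (H) hold with $J$ an interval, and let $f:\mathbb R\to\mathbb R$ have bounded variation. As $\Lambda\to\infty$, $|\Lambda|^{-1}\operatorname{Var}\operatorname{tr}f(H_\Lambda)$ converges to a number $\sigma_f^2$, and*
$$\frac{\operatorname{tr}f(H_\Lambda)-\mathbb E\operatorname{tr}f(H_\Lambda)}{\sqrt{|\Lambda|}}$$
*converges in law to $\mathcal N(0,\sigma_f^2)$. In particular this holds for $N(H_\Lambda,E)$ at every $E\in\mathbb R$. In that case the limit variance is positive if and only if $E\in J+[-2d,2d]$, the interior of the almost sure spectrum.*

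**Theorem 2.** *Let $d\ge1$ and let (H) hold. Then $E\mapsto\mathbb EN(H_\Lambda,E)/|\Lambda|$ has a continuous derivative $\rho_\Lambda$, and the functions $\rho_\Lambda$ converge locally uniformly on $\mathbb R$ as $\Lambda\to\infty$. The integrated density of states is therefore of class $C^1$.*

*Remark 1.* Up to a null set, every bounded and almost everywhere continuous density satisfies (H). Both theorems apply to all bounded unimodal densities. By the Cramér–Wold device, Theorem 1 also gives joint convergence at finitely many energies.

We recall some standard facts (cf. [AW]). Let $H=K+V$ be a finite real symmetric matrix with $V$ diagonal, and let $G=(H-z)^{-1}$, $\eta=\operatorname{Im}z>0$. Then
$$G_{xx}=\frac1{V_x-\Sigma_x(z)},\qquad \eta\sum_y|G_{xy}|^2=\operatorname{Im}G_{xx}.\tag1$$
Here $\Sigma_x$ is rational in $z$, does not depend on $V_x$, and $\operatorname{Im}\Sigma_x(z)>0$. If $V_x$ is independent of the other entries and has a density bounded by $D$, integration in $V_x$ gives Wegner's estimate
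$$\mathbb E\operatorname{Im}G_{xx}\le\pi D.\tag2$$
If this holds for all $x$, then $\mathbb EN(H,E)$ is Lipschitz in $E$, with constant $D$ times the size of the matrix. For any two symmetric matrices of the same size,
$$|N(H,E)-N(H',E)|\le\operatorname{rank}(H-H').\tag3$$

Let $H^{(x)}$ be $H$ without row and column $x$, and suppose that $H^{(x)}-E$ is invertible. Then $s_x=\Sigma_x(E)$ is the only value of $V_x$ for which $\det(H-E)=0$. We call it the *threshold* of $x$. By additivity of inertia under Schur complements,
$$N(H,E)=N(H^{(x)},E)+1_{\{V_x\le s_x\}}.\tag4$$
When $E$ is fixed and the $V_x$ are independent with densities, all principal submatrices of $H-E$ are almost surely invertible.

Now tile $\mathbb Z^d$ by translates of $Q_m=\{1,\dots,m\}^d$. Let $H'_\Lambda$ be obtained from $H_\Lambda$ by deleting the edges between different tiles. At most $d|\Lambda|/m$ edges are deleted. Let $s_x$ and $s'_x$ be the thresholds for $H_\Lambda$ and $H'_\Lambda$ at energy $E$. Both theorems follow from the next statement, which is proved in the last section.

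**Proposition.** *Let (H) hold and let $b\in C_c^2(J)$. There is a constant $C_b$ such that for all $m\ge4$, all $\Lambda$, all $E$ and all $S\subset\Lambda$,*
$$\sum_{x\in S}\mathbb E\Big|\mathbb E\big(b(s_x)-b(s'_x)\,\big|\,V_{\Lambda\setminus S}\big)\Big|\le C_b\,|\Lambda|\,(\log m)^{-1/(2d)}.$$

**Proof of Theorem 1.** We first show that $Y=N(H_\Lambda,E)-N(H'_\Lambda,E)$ satisfies
$$\varepsilon_m:=\sup_{\Lambda,E}\frac{\operatorname{Var}Y}{|\Lambda|}\longrightarrow0\qquad(m\to\infty).\tag5$$

Since $J$ is an interval, there is a sequence $b_j\in C_c^2(J)$ such that a bounded function $D$ with $\int b_j'D\,dv=0$ for all $j$ is a.e. constant on $J$. For every $\epsilon>0$ there is then a $k$ such that
$$\operatorname{Var}_\mu D\le\epsilon+k\sum_{j\le k}\Big|\int b_j'D\,dv\Big|\tag6$$
for all $D$ with $|D|\le1$ and total variation at most 2. Otherwise, Helly's theorem would give a pointwise limit of counterexamples which is a.e. constant on $J$ and has variance at least $\epsilon$.

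Fix $S\subset\Lambda$. For $x\in S$ put
$$D_x(v)=\mathbb P(s_x\ge v\mid V_{\Lambda\setminus S})-\mathbb P(s'_x\ge v\mid V_{\Lambda\setminus S}).$$
Then $\int b'D_x\,dv=\mathbb E(b(s_x)-b(s'_x)\mid V_{\Lambda\setminus S})$. Let $Y=\sum_{U\subset\Lambda}Y_U$ be the orthogonal Hoeffding decomposition (cf. [ES]). By (4),
$$\sum_{U:\,U\cap S=\{x\}}Y_U=\mathbb E(Y\mid V_{\Lambda\setminus S},V_x)-\mathbb E(Y\mid V_{\Lambda\setminus S})=D_x(V_x)-\int D_x\,d\mu .$$
So (6) and the Proposition give numbers $\delta_m\to0$, independent of $\Lambda$, $E$ and $S$, with
$$\sum_{U:\,|U\cap S|=1}\|Y_U\|_2^2\le\delta_m|\Lambda|.$$
We average over all $S\subset\Lambda$, as in the method of random restrictions [LMN], and get
$$\sum_U|U|2^{-|U|}\|Y_U\|_2^2\le\delta_m|\Lambda|.$$
By (4) we also have
$$\sum_U|U|\,\|Y_U\|_2^2=\sum_x\mathbb E\operatorname{Var}(Y\mid V_{\Lambda\setminus\{x\}})\le|\Lambda|.$$
Separating $|U|\le k$ from $|U|>k$, we obtain $\varepsilon_m\le2^k\delta_m+1/k$ for every $k$. This proves (5).

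We may suppose that $f$ has variation at most 1. Outside a countable set, which almost surely contains no eigenvalue, $f(\lambda)=c+\int1_{\{\lambda\le E\}}\,\gamma(dE)$ for a signed measure $\gamma$ of norm at most 1. Put $Z=\operatorname{tr}f(H_\Lambda)$ and $Z'=\operatorname{tr}f(H'_\Lambda)$. Minkowski's inequality gives $\operatorname{Var}(Z-Z')\le\varepsilon_m|\Lambda|$.

Reveal the $V_x$ in lexicographic order, and let $X_x$ and $X'_x$ be the martingale differences of $Z$ and $Z'$. By (3) they are bounded by 1. McLeish's theorem states that the row sums of a martingale difference array $(\xi_{n,i})$ converge in law to $\mathcal N(0,\sigma^2)$ provided that

1. $\max_i|\xi_{n,i}|\to0$ in probability,
2. $\sup_n\mathbb E\max_i\xi_{n,i}^2<\infty$,
3. $\sum_i\xi_{n,i}^2\to\sigma^2$ in probability.

For the array $X_x/\sqrt{|\Lambda|}$ the first two conditions are clear.

For the third, note that $\sum_x\|X_x-X'_x\|_2^2=\operatorname{Var}(Z-Z')$. Hence
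$$\Big\|\sum_xX_x^2-\sum_x(X'_x)^2\Big\|_1\le2\sqrt{\varepsilon_m}\,|\Lambda|.$$
The sums $\sum_{x\in B}(X'_x)^2$ over the tiles $B\subset\Lambda$ are iid, with mean $m^d\sigma_m^2:=\operatorname{Var}\operatorname{tr}f(H_{Q_m})$. These tiles cover all but $o(|\Lambda|)$ sites, so
$$\limsup_{\Lambda\to\infty}\Big\|\frac1{|\Lambda|}\sum_xX_x^2-\sigma_m^2\Big\|_1\le2\sqrt{\varepsilon_m}.$$
Thus $(\sigma_m^2)$ is a Cauchy sequence, and $|\Lambda|^{-1}\sum_xX_x^2$ converges in $L^1$ to its limit $\sigma_f^2$. This gives the central limit theorem and the convergence of the variance.

We turn to positivity of the variance. If $E\notin J+[-2d,2d]$, the count is almost surely constant. Otherwise we use an argument in the manner of [W] and [WA]. Write $E=v+e$ with $|e|<2d$ and $[v-2\delta,v+2\delta]\subset J$ for some $\delta>0$. For a tile $B\subset\Lambda$ consider the events
$$\{V_B\in[v-2\delta,v-\delta]^B\}\quad\text{and}\quad\{V_B\in[v+\delta,v+2\delta]^B\}.$$
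Both have probability at least some $p_m>0$. On the first, $N(H_B,E)\ge N(\Delta_B,e+\delta)$. On the second, $N(H_B,E)\le N(\Delta_B,e-\delta)$. The eigenvalues of $\Delta_B$ are $\sum_i2\cos(\pi k_i/(m+1))$, $1\le k_i\le m$, so for large $m$ these two bounds differ by at least $cm^d$, with $c>0$.

By (3), $\mathbb E(N(H_\Lambda,E)\mid V_B)$ equals $N(H_B,E)$ plus a constant, up to an error of at most $4dm^{d-1}$. Fix a large $m$ with $cm^d-8dm^{d-1}\ge1$. This conditional expectation then has variance at least $p_m/4$. Summing over the tiles by Bessel's inequality, we find that the limit variance is at least $p_m/(4m^d)$. ∎

**Proof of Theorem 2.** For $\operatorname{Im}z>0$ define the probability measure
$$p_{x,z}(dv)=\frac1\pi\,\mathbb E\operatorname{Im}\frac1{v-\Sigma_x(z)}\,dv .$$
For real $z$ let $p_{x,z}$ be the law of the threshold at energy $z$. By dominated convergence, $z\mapsto p_{x,z}$ is weakly continuous on the closed upper half-plane.

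Let $y\in\Lambda$ be a neighbour of $x$. Row $y$ of the identity $(H_\Lambda-z)G=1$ expresses row $x$ of $G$ through other rows. With (1) this gives
$$\operatorname{Im}G_{xx}\le(2d+1)\Big(\eta+|V_y-z|^2\operatorname{Im}G_{yy}+\sum_{w\sim y,\ w\ne x}\operatorname{Im}G_{ww}\Big).$$
Let $R\ge1$ and $|z|\le R$. Fix $V_x=v$ and apply (2) at the sites $y$ and $w$. We see that the part of $p_{x,z}$ coming from the event $\{|V_y|\le R\}$ has density at most $CR^2$. This bound passes to real $z$ by weak convergence. So for $b\in C_c^2(J)$ with $0\le b\le\sup\varphi$,
$$\int|\varphi-b|\,dp_{x,z}\le\mathbb P(|V_0|>R)\sup\varphi+CR^2\|\varphi-b\|_1.\tag7$$
Choosing first $R$ and then $b$, we can make (7) smaller than any $\epsilon>0$, uniformly in $\Lambda$, in $x$, and in $z$ from a given bounded set.

Consequently $z\mapsto\int\varphi\,dp_{x,z}$ is continuous on the closed half-plane. In the open half-plane it equals $\pi^{-1}\mathbb E\operatorname{Im}G_{xx}$, the Poisson integral of the averaged spectral measure at $x$. Hence $\rho_\Lambda$ exists, is continuous, and
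$$\rho_\Lambda(E)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\mathbb E\varphi(s_x).$$

In a tile $B\subset\Lambda$, the $s'_x$ are the thresholds of $H_B$. Apply (7) in $\Lambda$ and in these tiles, and apply the Proposition with $S=\Lambda$. For given $E_0$ and $\epsilon$, and $b$ chosen as above, we obtain
$$\limsup_{\Lambda\to\infty}\ \sup_{|E|\le E_0}|\rho_\Lambda(E)-\rho_{Q_m}(E)|\le2\epsilon+C_b(\log m)^{-1/(2d)}.$$
The right side can be made arbitrarily small, so the $\rho_\Lambda$ satisfy the uniform Cauchy criterion on $[-E_0,E_0]$. ∎

## Proof of the Proposition

At a fixed distance $\eta$ from the real axis, a perturbation of small relative rank is harmless. The difficulty is to let $\eta\to0$. Formulas (1) and (2) bound the $\eta$-derivative of the averaged Green function by $C/\eta$, which just fails to be integrable.

To improve this, we write the relevant part of the derivative as a derivative with respect to the *law* of the potential. We vary that law with a complex parameter, so that the averaged Green function is almost holomorphic in the parameter while Wegner's estimate stays valid. The prototype is Lloyd's model [L], where the average is exactly holomorphic in the parameter of the Cauchy law. We then apply the following form of Cauchy's estimate.

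**Lemma 1.** *Let $u$ be smooth on the disc $|\zeta|\le r$. Suppose that $|\operatorname{Im}u|\le M_0$, $|\bar\partial u|\le M_1$ and $|\bar\partial u(\zeta)-\bar\partial u(0)|\le M_2|\zeta|$. Then for $0<s\le r$,*
$$|\partial u(0)|\le2M_0/r+M_1\big(1+2\log(r/s)\big)+2M_2s.$$

**Proof.** Let $c_k(\varrho)$ be the $k$-th Fourier coefficient of $u$ on the circle of radius $\varrho$. The $(k+1)$-st coefficient of $\bar\partial u$ on this circle is $\frac12\varrho^k(\varrho^{-k}c_k)'$.

For $k=-1$ this gives $|c_{-1}(r)|\le M_1r$. Since $|c_1-\overline{c_{-1}}|\le2M_0$, we get $|c_1(r)|/r\le2M_0/r+M_1$. For $k=1$ it gives $|(c_1/\varrho)'|\le2\min(M_1/\varrho,M_2)$. We integrate this over $(0,r)$ and use that $c_1(\varrho)/\varrho\to\partial u(0)$ as $\varrho\to0$. ∎

Let $K$ be a real symmetric matrix indexed by a finite set $S$. For $B\subset S$, let $K^B$ be $K$ with the entries between $B$ and $S\setminus B$ replaced by zero. We call $K$ *$n$-decomposable* if $|S|\le n$ and, for every integer $\ell\ge1$, there is a partition of $S$ into blocks $B$ with
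$$|B|\le\ell^d,\qquad\sum_B\operatorname{rank}(K-K^B)\le8dn/\ell.\tag8$$
Given a compact interval $I$, we call $a\in C^2(\mathbb R)$ *admissible* if it vanishes outside $I$, $0\le a\le1$, and $|a'|,|a''|\le1$.

**Lemma 2.** *Let $K$ be $n$-decomposable, let $V_x$, $x\in S$, be independent and uniform on $I$, and let the functions $a_x$ be admissible. Put $G=(K+V-i\eta)^{-1}$ and*
$$\Phi(\eta)=\sum_{x\in S}\mathbb E\big[a_x(V_x)\operatorname{Im}G_{xx}\big].$$
*Let $s_x$ be the thresholds of $K+V$ at energy $0$. Then for $0<\eta\le1/2$,*
$$\Big|\Phi(\eta)-\frac\pi{|I|}\sum_{x\in S}\mathbb Ea_x(s_x)\Big|\le Cn\Big(\log\frac1\eta\Big)^{-1/(2d)},$$
*where $C$ depends only on $d$ and $I$.*

**Proof.** By (1), integration in $V_x$ turns $a_x(V_x)\operatorname{Im}G_{xx}$ into $\pi/|I|$ times the Poisson integral of $a_x$ at $\Sigma_x(i\eta)$. So the sum subtracted from $\Phi(\eta)$ is $\Phi(0+)$. By (2), $0\le\Phi\le Cn$.

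Put $\eta_\ell=e^{-2\ell^d}$. We will prove, for all $\ell\geq\ell_0(d)$, that
$$|\Phi(\eta)-\Phi(\eta')|\le Cn\ell^{-1/2}\qquad\text{for }\eta,\eta'\in[\eta_{2\ell},\eta_\ell].\tag9$$
The lemma follows by summing (9) over $\ell,2\ell,4\ell,\dots$. Fix $\ell$ and a partition satisfying (8), and put
$$r=e^{-\ell^d},\qquad\tau=\ell^{1/2},\qquad T=\ell^{d+1},\qquad q=4d+1.$$

Let $W_B$ be the diagonal matrix with entries $a_x(V_x)1_B(x)$. Define
$$H_{B,t}=K+V+tW_B,\qquad G_{B,t}=(H_{B,t}-i\eta)^{-1},\qquad F_B(t,\eta)=\mathbb E\operatorname{Im}\operatorname{tr}(W_BG_{B,t}).$$
Then $\Phi(\eta)=\sum_BF_B(0,\eta)$.

For real $|t|\le1/2$, the map $\theta_{x,t}(v)=v+ta_x(v)$ is a diffeomorphism of $I$. The law of $\theta_{x,t}(V_x)$ has density $w_{x,t}=(\theta_{x,t}^{-1})'$ with respect to the uniform law, and
$$w_{x,t}\le2,\qquad|\partial_t\theta_{x,t}^{-1}|\le2,\qquad|\partial_t\log w_{x,t}|\le4.\tag{10}$$

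We split $F_B$ according to its frequencies in $t$. Let
$$\kappa(t)=\frac1\pi\operatorname{Re}\sum_{j=1}^q(1+it)^{-j}=\operatorname{Re}\frac{1-(1+it)^{-q}}{\pi it},\qquad\kappa_\lambda(t)=\lambda\kappa(\lambda t).$$
Then $\int\kappa=1$, $\kappa'\in L^1$ and $|\kappa(t)|\le C(1+|t|)^{-q-1}$. On the real line $\kappa_T-\kappa_\tau=2\operatorname{Re}g_0$, where
$$g_0(t)=\frac{(1+i\tau t)^{-q}-(1+iTt)^{-q}}{2\pi it}.$$
The function $g_0$ is holomorphic near the closed lower half-plane, and
$$|g_0(t)|\le C\tau^{-q}\qquad\text{for }\operatorname{Im}t\le0,\ |t|\ge1/4.\tag{11}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-1/2,1/2)$ and equal to 1 on $[-1/4,1/4]$. On $\mathbb R$ put $g=\chi g_0$, so that $|g|\le CT$ and $|g'|\le CT^2$. Define
$$L(\eta)=\sum_B\int\chi\kappa_\tau F_B\,dt,\qquad M(\eta)=\sum_B\int(g+\bar g)F_B\,dt.$$
Their sum is $\sum_B\int\chi\kappa_TF_B\,dt$.

*High frequencies.* A change of variables gives
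$$F_B(t,\eta)=\sum_{x\in B}\mathbb E\Big[a_x(\theta_{x,t}^{-1}(V_x))\prod_{y\in B}w_{y,t}(V_y)\,\operatorname{Im}G_{xx}\Big].$$
By (10) and (2), $0\le F_B\le C|B|$ and $|\partial_tF_B|\le C|B|^2$ for $|t|\le1/2$. Therefore
$$|\Phi(\eta)-L(\eta)-M(\eta)|\le C\sum_B|B|^2/T\le Cn/\ell.\tag{12}$$

*Low frequencies.* Put
$$N_\eta(H)=\frac1\pi\int N(H,E)\,\frac{\eta\,dE}{E^2+\eta^2}.$$
Then $\operatorname{Im}\operatorname{tr}(W_BG_{B,t})=-\pi\,\partial_tN_\eta(H_{B,t})$, and so
$$L(\eta)=\pi\sum_B\int(\chi\kappa_\tau)'(t)\,\mathbb EN_\eta(H_{B,t})\,dt.$$
In the term with index $B$ we replace $K$ by $K^B$. Since $\|(\chi\kappa_\tau)'\|_1\le C\tau$, the total error is at most $C\tau n/\ell$, by (3) and (8).

After this replacement the matrix is a direct sum. The summand on $S\setminus B$ does not depend on $t$, so it contributes zero. For the summand on $B$, the mean counting function is bounded by $|B|$ and, by (2) and (10), is $C|B|$-Lipschitz. Its $\mathbb EN_\eta$ therefore differs from its $\mathbb EN(\cdot,0)$ by at most $C|B|\sqrt\eta$. For $\eta,\eta'\le\eta_\ell=r^2$ we get
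$$|L(\eta)-L(\eta')|\le C\tau n(\ell^{-1}+r)\le Cn\ell^{-1/2}.\tag{13}$$

*Middle frequencies.* Fix $\eta\le\eta_\ell$ and put $k_B(t)=\operatorname{tr}(W_BG_{B,t}^2)$. This function is a derivative in two ways:
$$\partial_\eta\operatorname{tr}(W_BG_{B,t})=ik_B(t),\qquad\partial_t\operatorname{tr}G_{B,t}=-k_B(t).\tag{14}$$
We claim that, for every value of the potential,
$$\Big|\int g\,k_B\,dt\Big|\le C\tau^{-q}\,\eta^{-1}\sum_{x\in B}\operatorname{Im}G_{xx}.\tag{15}$$

To prove this, we omit the index $B$ on $W$, $G_t$ and $k$. Since $W\ge0$, $G_t$ is holomorphic near $\{\operatorname{Im}t\le0\}$. If $\psi=G_tW^{1/2}\xi$, taking the imaginary part of $\langle\psi,(K+V+tW-i\eta)\psi\rangle$ gives
$$|\operatorname{Im}t|\,\|W^{1/2}\psi\|^2\le\|W^{1/2}\psi\|\,\|\xi\|.$$
Thus $\|W^{1/2}G_tW^{1/2}\|\le1/|\operatorname{Im}t|$. By the resolvent identity,
$$W^{1/2}G_t=(1-tW^{1/2}G_tW^{1/2})W^{1/2}G.$$
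As $G_t$ is a symmetric matrix, (1) now yields, for $|t|\le1$ and $\operatorname{Im}t<0$,
$$|k(t)|\le\|W^{1/2}G_t\|_{HS}^2\le\frac4{|\operatorname{Im}t|^2}\|W^{1/2}G\|_{HS}^2\le\frac4{\eta\,|\operatorname{Im}t|^2}\sum_{x\in B}\operatorname{Im}G_{xx}.\tag{16}$$

Take the almost analytic extension (cf. [HS])
$$\tilde\chi(t_1+it_2)=\big(\chi(t_1)+it_2\chi'(t_1)-\tfrac12t_2^2\chi''(t_1)\big)\chi(t_2).$$
The function $\bar\partial\tilde\chi$ is supported in $\{1/4\le|t|\le1\}$ and is bounded by $Ct_2^2$. By Stokes' formula,
$$\Big|\int_{\mathbb R}\chi g_0k\,dt\Big|\le2\iint_{t_2<0}|\bar\partial\tilde\chi|\,|g_0|\,|k|\,dt_1dt_2 .$$
Together with (11) and (16), this proves (15).

We need a similar bound with $\bar g$ in place of $g$, and for this we vary the law. Let $\nu_B$ be the uniform law on $I^B$, and let $\nu_B^t$ be its image under $(\theta_{x,t})_{x\in B}$. By (10), $\nu_B^t\le2^{\ell^d}\nu_B$. For $|\zeta|\le r$ put
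$$\nu_{B,\zeta}=\nu_B-\int\big(\zeta\,\overline{g'(t)}+\bar\zeta\,g'(t)\big)\,\nu_B^t\,dt.$$
This is a real measure of total mass 1. Since $r\,2^{\ell^d}T^2\to0$ as $\ell\to\infty$, for large $\ell$ we have
$$\tfrac12\nu_B\le\nu_{B,\zeta}\le\tfrac32\nu_B.\tag{17}$$
So $P_\zeta=\bigotimes_B\nu_{B,\zeta}$ is a probability measure, and $P_0$ is the original law. We apply Lemma 1 to
$$u(\zeta)=\int\operatorname{tr}G\,dP_\zeta,$$
which is a polynomial in $\zeta$ and $\bar\zeta$. Let $\mathbb E_\zeta^B$ denote expectation under $P_\zeta$ with the factor $\nu_{B,\zeta}$ replaced by $\nu_B$.

First, for $x\in B$, (17) and (2) give
$$\int\operatorname{Im}G_{xx}\,dP_\zeta\le\tfrac32\,\mathbb E^B_\zeta\operatorname{Im}G_{xx}\le C.$$
So we can take $M_0=Cn$.

Next we differentiate the product measure, integrate by parts in $t$, and use (14):
$$\partial u=-\sum_B\mathbb E_\zeta^B\int\bar g\,k_B\,dt,\qquad\bar\partial u=-\sum_B\mathbb E_\zeta^B\int g\,k_B\,dt.\tag{18}$$
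By (15) and (2) we can take $M_1=Cn\tau^{-q}/\eta$.

Finally, apply $\partial$ or $\bar\partial$ to the second formula in (18). In the same way we obtain a sum over pairs $B\ne B'$. Each term is an integral, against $g(t)\overline{g(t')}$ or $g(t)g(t')$, of the expectation of $-\partial_{t'}\operatorname{tr}(W_B\tilde G^2)$, where
$$\tilde G=(K+V+tW_B+t'W_{B'}-i\eta)^{-1}.$$
In this expectation the blocks $B$ and $B'$ carry the uniform law. We have
$$|\partial_{t'}\operatorname{tr}(W_B\tilde G^2)|\le2\sum_{x\in B,\,y\in B'}|\tilde G_{xy}|\,|(\tilde G^2)_{xy}|.$$
The right side depends only on the potential $V+tW_B+t'W_{B'}$, whose law is at most $4^{\ell^d+1}P_\zeta$ by (17). Moreover,
$$\sum_{x,y}|G_{xy}||(G^2)_{xy}|\le\|G\|_{HS}\|G^2\|_{HS}\le n\eta^{-3}.$$
The first derivatives of $\bar\partial u$ are thus bounded by $CT^24^{\ell^d}n\eta^{-3}$. Since $\eta\le e^{-2\ell^d}$, we can take $M_2=Cn\eta^{-4}$.

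By (14) and (18), $|M'(\eta)|\le|\partial u(0)|+|\bar\partial u(0)|$. Lemma 1 with $s=\eta^4$ gives
$$|M'(\eta)|\le Cn\Big(\frac1r+\frac{\tau^{-q}}\eta\log\frac1\eta\Big).$$
The integral of the right side over $[\eta_{2\ell},\eta_\ell]$ is at most $Cn(r+\tau^{-q}\ell^{2d})\le Cn\ell^{-1/2}$. With (12) and (13), this proves (9). ∎

**Proof of the Proposition.** The function $b$ is a finite linear combination of functions admissible for compact intervals contained in $J$. We may therefore suppose that $b$ is admissible for one such interval $I$.

By (H), $\mu=p\,\mathrm{Unif}(I)+(1-p)\mu'$ for some $0<p<1$ and some absolutely continuous law $\mu'$. Generate each $V_x$ by first choosing one of these two components, independently for different sites. Let $S_0$ be the set of $x\in S$ for which the uniform component was chosen.

Let $e_x\in\{-1,1\}$ be the sign of the conditional expectation in the Proposition. For $x\in S$, the variable $e_x(b(s_x)-b(s'_x))$ is a function of $(V_y)_{y\ne x}$, so it is independent of the event $\{x\in S_0\}$. The sum to be estimated therefore equals
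$$\frac1p\,\mathbb E\sum_{x\in S_0}e_x\big(b(s_x)-b(s'_x)\big).\tag{19}$$
We condition on $S_0$ and on $V_{\Lambda\setminus S_0}$. The signs are then fixed, and the $V_x$, $x\in S_0$, are independent and uniform on $I$.

Let $P$ be the projection onto the coordinates in $S_0$. Put $A=H_\Lambda-E-VP$ and $A'=H'_\Lambda-E-VP$. Almost surely, all their principal submatrices on subsets of $\Lambda\setminus S_0$ are invertible. Let $K$ and $K'$ be their Schur complements on $S_0$. By the determinant formula for Schur complements, $s_x$ and $s'_x$ are the thresholds of $K+V$ and $K'+V$ at energy 0.

On the range of $P$ we have $(K-i)^{-1}=P(A-iP)^{-1}P$, and likewise for $K'$. Inversion preserves the rank of a difference, so
$$\operatorname{rank}(K-K')\le\operatorname{rank}(A-A')\le2d|\Lambda|/m.\tag{20}$$

The matrices $K$ and $K'$ are $|\Lambda|$-decomposable. Indeed, cut $\Lambda$ along the grid of side $\ell$, and let $e(Q)$ be the number of edges of $\Lambda$ leaving a piece $Q$. Then $\sum_Qe(Q)\le2d|\Lambda|/\ell$. The Schur complement of $A^Q$ has no entries between $B=Q\cap S_0$ and $S_0\setminus B$. By the argument for (20), it differs from $K$ by a matrix of rank at most $2e(Q)$. Each of the two off-diagonal blocks of $K$ thus has rank at most $2e(Q)$. Hence $\operatorname{rank}(K-K^B)\le4e(Q)$, and (8) follows. The same reasoning applies to $K'$.

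Apply Lemma 2 to $K$ and to $K'$, with $n=|\Lambda|$ and $\eta=m^{-1/2}$. Take first $a_x=b\,1_{\{e_x=1\}}$ and then $a_x=b\,1_{\{e_x=-1\}}$. In both cases the values of $\Phi(\eta)$ for $K$ and $K'$ differ by at most the mean trace norm of the difference of the resolvents. By (20) this is at most
$$2\eta^{-1}\operatorname{rank}(K-K')\le4d|\Lambda|m^{-1/2}.$$
So the conditional expectation of the sum in (19) is at most $C|\Lambda|(\log m)^{-1/(2d)}$, with $C$ depending only on $d$ and $I$. Taking the expectation completes the proof. ∎

*Remark 2.* For the uniform law on $I$ the proof gives a modulus of continuity for the density of states $\rho$. The measures $p_{x,z}$ then have bounded densities for bounded $z$. Apply Lemma 2 to $K=\Delta_\Lambda-E$, with $a_x$ equal to $c\epsilon^2$ times a cutoff which is 1 on $I$ except within $\epsilon$ of its endpoints. For bounded $E$, this shows that $\rho_\Lambda(E)$ differs from its Poisson integral at $E+i\eta$ by at most $C\epsilon+C\epsilon^{-2}(\log1/\eta)^{-1/(2d)}$. The Poisson integral is $C/\eta$-Lipschitz in $E$, and $\rho$ has compact support. Taking $\eta=|E-E'|^{1/2}$ and optimizing in $\epsilon$, we obtain
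$$|\rho(E)-\rho(E')|\le C\,\big|\log|E-E'|\big|^{-1/(6d)}\qquad\text{for }0<|E-E'|\le1/4 .$$

*Remark 3.* The argument moves the potential continuously inside $J$. It therefore says nothing about singular laws such as the Bernoulli law. Connectedness of $J$ enters the central limit theorem only through (6). We do not obtain differentiability of $\rho$.
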